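\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb,cite}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}

\begin{document}

\begin{center}
{\LARGE The Goldstone Boson of an Interacting\\[4pt] Lattice Bose Gas}\\[20pt]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We consider the spin-$\frac12$ XXZ model on $\Z^d$, $d\ge2$, with anisotropy $0<\Delta<1$, that is, hard core bosons with nearest neighbour repulsion at half filling. Suppose that the ground state breaks the $U(1)$ symmetry, as is known for $d=3$, and for $d=2$ with $\Delta\le0.22$. We prove that the dynamical structure factors of the charge and of the order parameter both concentrate on a single line $E=c_s|k|$ as $k\to0$. The two fluctuation fields converge, together with their dynamics, to the canonical pair of a free massless boson. The squared velocity is the ratio of superfluid stiffness and compressibility. No small parameter is used, and the symmetry breaking field is removed before the long wavelength limit.
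\begin{center}{\bf Keywords}\end{center}
Goldstone boson, quantum fluctuations, Feynman relation, superfluidity, random loops.
\end{abstract}

\section{Introduction}

If a ground state of a system with short range interactions breaks a continuous symmetry, then there is no energy gap above it. This is the Goldstone theorem \cite{Go,LPW}. Physicists expect much more. In a Bose fluid at zero temperature, the long wavelength fluctuations of density and phase should be the conjugate coordinates of one free boson, the phonon. It should carry their entire spectral weight, and its velocity should be fixed by the compressibility and the superfluid density \cite{Fe,GN,Jo,HH}.

Michoel and Verbeure \cite{MV} formulated this picture for quantum spin systems in terms of the fluctuation operators of \cite{GVV}. They obtain a harmonic oscillator from the fluctuations of the charge and of the order parameter under two hypotheses: a central limit theorem at wave vector $k\neq0$, and a spectral measure of the charge consisting of a single peak. They argue that the second hypothesis becomes exact as $k\to0$. However, the width and the position of the peak tend to zero together, and what is needed is that their ratio vanishes. Symmetry breaking alone cannot imply this, since the total charge of two uncoupled systems with different velocities has two peaks.

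For interacting lattice models, sum rules and infrared bounds give the order of magnitude of the structure factors and of the relevant energies \cite{PS,Mo,Ko}. They leave the line shape open. Bogoliubov's spectrum has been derived in scaling limits with effectively weak interaction \cite{Se,BBCS}. For the classical Villain model at low temperature, spin wave asymptotics of the two-point function is proved in \cite{DW}.

In this paper we prove the full picture for a non-solvable quantum model at fixed coupling, the easy-plane XXZ model, \emph{assuming only that the symmetry is broken}. For the charge $n$ and the phase $\varphi$ we show that, as $k\to0$,
\[
S_n(k,dE)\sim\frac{\kappa c_s|k|}{2}\,\delta(E-c_s|k|)\,dE,\qquad
S_\varphi(k,dE)\sim\frac{1}{2\kappa c_s|k|}\,\delta(E-c_s|k|)\,dE .
\]
Here $\kappa$ is the compressibility and $\kappa c_s^2$ is the superfluid stiffness, both defined by the response to a slowly varying gauge field (Theorem \ref{th:spec}). The fluctuation operators converge at all macroscopic times to a free field (Theorem \ref{th:field}).

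We use the random loop representation \cite{To,AN,Ue}, in which symmetry breaking means that infinite loops are present. We show that these loops are Brownian on large scales. Elboim and Sly \cite{ES} proved diffusive behaviour for the related interchange process, without loop weights, in high dimension and at a large parameter. Our method is different, and Brownian behaviour of typical loops is not enough for us. A vanishing fraction of unusually dense or unusually fast loops could still carry a finite part of the spectral weight. The main step is to exclude such loops. Gaussian domination \cite{DLS} forces them to pass close to ordinary loops very often, and at each encounter a local change of the configuration gives them an ordinary continuation.

Several ideas are borrowed. The argument just described has the form of a good-$\lambda$ inequality \cite{BG}. Lemma \ref{le:block} is a two-block estimate in the sense of \cite{GPV}, and Lemma \ref{le:ind} is inspired by the indistinguishability of infinite clusters \cite{LS}. Line integrals are treated as in rough path theory \cite{FH}. The combination of causality and positivity at the end of the proof of Theorem \ref{th:spec} comes from the theory of passive systems \cite{Vl}.

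Some questions remain open. We obtain no rate for the damping, and we do not exclude spectrum of vanishing weight below the line. The endpoints $\Delta=0,1$ and other fillings are not covered. At $\Delta=0$ the only missing input is the bound for $\sigma^3$ in the proof of Lemma \ref{le:gd}.

\section{The model and its loops}

\subsection{Introduction}

Let $\sigma^1_x,\sigma^2_x,\sigma^3_x$ be the Pauli matrices at $x\in\Z^d$, $d\geq 2$, in a basis where $\sigma^1$ is diagonal and $\sigma^2$ is real. Fix $0<\Delta<1$. On a cubic torus $\Lambda$ of even side put
\[
H_{\Lambda,h}=\sum_{\langle xy\rangle}\Phi_{xy}-h\sum_x\sigma^1_x,\qquad
\Phi_{xy}=-\tfrac12\bigl(\sigma^1_x\sigma^1_y+\sigma^2_x\sigma^2_y-\Delta\sigma^3_x\sigma^3_y\bigr).
\]
Let $e(h)$ be the ground state energy per site in infinite volume, and let $m=-e'(0+)$.

\begin{assumption}\label{as}
The symmetry is spontaneously broken: $m>0$.
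\end{assumption}

This follows from long range order \cite{KT}. It therefore holds for $d=3$ and all $\Delta$ in our range \cite{KK}. For $d=2$ it holds if $\Delta\le0.22$ \cite{WM}, and at further values of $\Delta$ by the computer assisted proof \cite{Ch}. It is assumed throughout.

Let $\omega$ be any limit of Gibbs states along a sequence $\Lambda_j\uparrow\Z^d$, $\beta_j\to\infty$, $h_j\downarrow0$ for which $\omega(\sigma^1_0)=m$. The usual states, in which the field is removed last, are of this kind. Then $\omega$ is a translation invariant ground state of the zero field dynamics $\alpha_t$. We write $\Omega$ and $H\ge0$ for its GNS vector and Hamiltonian. Its imaginary time correlation functions are the limits of the finite volume ones, because the real time functions converge and the analytic continuations are uniformly bounded.

For cubes $\Lambda\uparrow\Z^d$ we have
\begin{equation}\label{lln}
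\Bigl\|\frac1{|\Lambda|}\sum_{x\in\Lambda}(\sigma^1_x-m)\Omega\Bigr\|+\Bigl\|\frac1{|\Lambda|}\sum_{x\in\Lambda}\sigma^2_x\Omega\Bigr\|\to0 .
\end{equation}
Indeed, almost every ergodic component of $\omega$ has energy density $e(0)$. After a rotation about the third axis it is a trial state for $e(h)$, so its planar magnetization has length at most $m$. The mean of the first coordinate is $m$, so this magnetization is almost surely $(m,0)$.

Constants $c,C>0$ may change from line to line. They depend on $d$, $\Delta$, the order of a moment and fixed test functions.

\subsection{Loop representation}

Space-time is $\Z^d\times\R\subset\R^D$, $D=d+1$, with Lebesgue measure $dx$ and the maximum norm. The imaginary time $\tau$ is the vertical coordinate and has index $0$. We have
\[
-\Phi_{xy}=\tfrac{1-\Delta}2\,\mathsf T+\tfrac{1+\Delta}2\,\mathsf Q-\tfrac12,\qquad \sigma^1=2|+\rangle\langle+|-1,
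\]
where $\mathsf T$ is the transposition and $\mathsf Q=\sum_{s,s'}|ss\rangle\langle s's'|$. Expanding the Gibbs operator gives the following measure $\Pb_j$ \cite{Ue}. Each edge carries a Poisson process of \emph{links}: crosses at rate $(1-\Delta)/2$ and bars at rate $(1+\Delta)/2$. Each site carries \emph{marks} at rate $2h_j$. A loop moves vertically and jumps across every link it meets, keeping its direction at a cross and reversing it at a bar. Each loop without a mark has weight $2$.

Cutting the loops at the marks leaves open pieces and closed loops. The expectation of a time ordered product of one-site matrices is the mean of a product over these. Each factor is obtained by multiplying the matrices in the order in which they are met, transposed where the motion is downward, and applying
\begin{equation}\label{rule}
\langle+|\cdot|+\rangle\ \text{ on an open piece},\qquad \tfrac12\tr\ \text{ on a closed loop}.
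\end{equation}

One link changes the weight by a factor between $\frac12$ and $2$. Let $\xi$ be the configuration and $d\zeta$ the Poisson intensity on sets of $k$ links. The Mecke formula gives, for $F\ge0$,
\begin{equation}\label{mecke}
2^{-k}\!\int\! d\zeta\,\E F(\xi,\zeta)\le\E\!\sum_{\zeta\subset\xi,\,|\zeta|=k}\!F(\xi\setminus\zeta,\zeta)\le2^{k}\!\int\! d\zeta\,\E F(\xi,\zeta).
\end{equation}
The local densities with respect to the Poisson measure are uniformly integrable. So along a subsequence $\Pb_j$ converges, on all bounded local functions, to a measure $\Pb$ without marks. It satisfies (\ref{mecke}) and is invariant under translations, lattice symmetries and $\tau\to-\tau$.

The loops $\gamma$ of $\Pb$ are closed or doubly infinite. Their \emph{length} $|\gamma|$ counts vertical parts only. We write $\gamma_x$ for the loop through $x$, $\cI$ for the union of the infinite loops, $\ell_\gamma(f)=\int_\gamma f\,dx$, and $\ell_\gamma(A)=|\gamma\cap A|$.

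Give $x$ a uniformly chosen direction, and let $X_t$ be the point at length $t$ from $x$ along its loop. This flow preserves Lebesgue measure on directed points. Let $N_t$ count the jumps up to length $t\wedge|\gamma_x|$. A link is crossed at most twice, so (\ref{mecke}), applied to the first $k$ links met, gives
\begin{equation}\label{jumps}
\Pb(N_t\ge2k)\le(4dt)^k/k!\,.
\end{equation}

A \emph{window} is the product of a spatial cube and a $\tau$-interval. It is \emph{empty} if no link or mark touches it. Take two vertical lines in an empty window of side $b$, joined by a shortest path of edges $e_1,\dots,e_k$. An \emph{exchange} inserts crosses on $e_1,\dots,e_k,\dots,e_1$ at arbitrary increasing times in the window. It uses at most $2db$ links and transposes the two lines. Every other line leaves the window where it did before, after a detour inside it. If the middle link is a bar instead, the two lower ends are joined, and so are the two upper ends.

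\begin{lemma}\label{le:loop}
The rule (\ref{rule}) holds for $\omega$ and $\Pb$, with infinite loops in place of open pieces. In particular $\Pb(x\in\cI)=m$, and the imaginary time two-point function of $\sigma^2$ is $\Pb(\gamma_x=\gamma_y)$.
\end{lemma}

\begin{proof}
Let $p_j(M)$ be the probability that $x$ lies on an unmarked loop longer than $M$, and let $m_j\to m$ be the probability that it lies on an open piece. Increase the field by $h>0$. By (\ref{rule}), Jensen's inequality and $\cosh u\ge\max(1,e^u/2)$, the logarithm of the partition function grows by at least $h(m_j+p_j(M))-M^{-1}\log2$ per unit volume. Hence
\[
m+\limsup_jp_j(M)\le\frac{e(0)-e(h)}h+\frac{\log2}{Mh},
\]
and $\lim_M\limsup_jp_j(M)=0$.

Now fix $x,y$. With probability close to one there is, at bounded distance, a vertical interval free of links and marks that spans the times of $x$ and $y$, and thin empty windows connect it to $x$ and to $y$. Suppose that an unmarked arc longer than $M$ joins $x$ to $y$. At most two exchanges close this arc, or one of the two parts into which the interval cuts it, to an unmarked loop longer than $M/3$. By (\ref{mecke}), such arcs have vanishing probability in the same double limit.

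Thus, outside an event of arbitrarily small probability, the configuration in a large ball determines how a bounded region is divided into pieces, and the pieces leaving the ball are the open ones. So (\ref{rule}) passes to the limit.
\end{proof}

\subsection{Two inequalities}

A lattice vector field $v$ consists of a function $v_0$ on space-time and functions $v_{xy}(\tau)=-v_{yx}(\tau)$ on the edges. We take $v$ compactly supported with $|v|\le1$, and write $\|v\|$ for its $L^2$ norm. For an arc or loop $s$, let $J(s)$ be one of the following:
\begin{enumerate}
\item[(a)] $\int_s\dv v\,dx$, if $v_0$ is Lipschitz in $\tau$;
\item[(b)] the line integral of $v$ along $s$, if $v_0$ is constant on each pair of sites $\{x,x+e_1\}$ with $x^1$ even.
\end{enumerate}
Let $\cP$ be an independent Poisson set of intensity $\mu$ in a bounded, possibly empty, region $O$. A \emph{segment} is a whole loop, or an arc with both ends in $\cP$.

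\begin{lemma}\label{le:gd}
We have $\E\prod_\gamma\cosh J(\gamma)\le e^{C\|v\|^2}$, and in case (a) also $\E\exp\int_\cI\dv v\le e^{C\|v\|^2}$. For $0<z\le1$,
\begin{equation}\label{gd}
\E\max_{\cS}\,(z^2/8)^{|\cS|}\exp\sum_{s\in\cS}|J(s)|\le\exp\bigl(C\|v\|^2+Cz\mu|O|\bigr),
\end{equation}
where $\cS$ runs over finite families of non-overlapping segments.
\end{lemma}

\begin{proof}
We use Gaussian domination \cite{DLS} in the following form. For real $u_{xy}$, adding to $H_{\Lambda,h}$ one of the sums
\[
\sum u_{xy}(\sigma^1_x-\sigma^1_y),\qquad\sum u_{xy}(\sigma^2_x-\sigma^2_y),\qquad\sum u_{xy}(\sigma^3_x+\sigma^3_y)
\]
multiplies the partition function by at most $\exp(C\beta\sum u_{xy}^2)$. For the first two sums, the interaction is ferromagnetic in the real matrices $\sigma^1,\sigma^2,i\sigma^3$. For the third, rotate one sublattice by $\pi$ about the first axis and use a basis in which $\sigma^1,i\sigma^2,\sigma^3$ are real. Here $\Delta>0$ is needed. In both cases the field term is real and reflection invariant.

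By the Trotter formula and H\"older's inequality for traces, the bound extends to $\tau$-dependent $u$. A further term in the generator costs at most the exponential of the integrated norm of its Hermitian part.

In case (a), insert $\sigma^2\dv v$ in the time ordered exponential. Conjugation by $\exp\sum_xv_0(x,\tau)\sigma^2_x$ removes $\partial_\tau v_0$. It changes the Hamiltonian by an anti-Hermitian term and a term of norm $O(\sum_xv_0^2)$. In case (b), insert $v_0\sigma^3$ and replace $\Phi_{xy}$ by $e^{-v_{xy}\sigma^3_x}\Phi_{xy}e^{v_{xy}\sigma^3_x}$. The Hermitian part of $\Phi_{xy}$ changes by $O(v_{xy}^2)$. In both cases (\ref{rule}) gives each piece the weight $\cosh J$; for (b), note that $\sigma^3$ is antisymmetric. This proves the first bound. Using $\sigma^1$ in place of $\sigma^2$ proves the second.

Finally, insert also $z\mu|+\rangle\langle+|$ on $O$, at a cost $e^{Cz\mu|O|}$. Expand in this term. Each insertion cuts a loop and loses at most a factor $2$. Hence the right side of (\ref{gd}) bounds
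\[
\E\sum_{\mathcal K\subset\cP}(z/2)^{|\mathcal K|}\prod\cosh J,
\]
where the product is over the pieces obtained by cutting at $\mathcal K$. Keep only the term in which $\mathcal K$ is the set of ends of $\cS$.
\end{proof}

The Fourier transform of $\Pb(\gamma_0=\gamma_x)$ has no atom at $p=0$, by (\ref{lln}). The first bound of Lemma \ref{le:gd}, to second order in $v$, then shows that it has a density bounded by $C|p|^{-2}$. We call this the infrared bound.

\begin{lemma}\label{le:ly}
For bounded $f\ge0$ of compact support, $\operatorname{Var}\sum_\gamma\ell_\gamma(f)^2\le\frac23\,\E\sum_\gamma\ell_\gamma(f)^4$.
\end{lemma}

\begin{proof}
Let $\phi=\sum_\gamma\pm\ell_\gamma(f)$ with independent fair signs. The claim is $\E\phi^4\le3(\E\phi^2)^2$. By the Hadamard factorization, as in \cite{Ne}, it suffices that $\E_je^{u\phi}\ne0$ for $\operatorname{Re}u>0$ in finite volume. This is the Lee--Yang theorem \cite{As,SF} for the field $uf\sigma^2$. We recall why it allows a time dependent field.

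In the real eigenbasis of $\sigma^2$, attach to a matrix $M$ the polynomial $\sum M_{ss'}z^sw^{s'}$. For $1+t\mathsf T$, $t>0$, it is
\[
(1+z_1w_1)(1+z_2w_2)+t(1+z_1w_2)(1+z_2w_1).
\]
It has no zero in the open unit polydisc, since $z\mapsto(1+zw_1)/(1+zw_2)$ maps the disc onto a convex set omitting $0$. The polynomial of $1+t\mathsf Q$ is obtained by interchanging $z_2$ and $w_2$. The matrices $1+t\sigma^1$ with $|t|<1$, and $e^{u\sigma^2}$ with $\operatorname{Re}u\ge0$, have the same property. By Asano contraction, so does any product of such invertible factors, and its trace against $\prod_xe^{u_x\sigma^2_x}$, $\operatorname{Re}u_x>0$, is non-zero. The Trotter formula and Hurwitz's theorem finish the proof.
\end{proof}

\section{Absence of anomalous loops}

\subsection{Introduction}

In this section we prove diffusive bounds on all moments of occupation times, displacements and areas. We start with a consequence of Lemma \ref{le:gd}: the density of a union of few segments cannot vary rapidly in many places.

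For $w=2^j$, a \emph{$w$-block} is a dyadic cube of side $w$ in space-time. We write $Q_w(x)$ for the $w$-block containing $x$, $Q^+$ for the parent of $Q$, and $F[A]=|F\cap A|/|A|$. Let $\cF$ be the union of a random family $\cS$ of non-overlapping segments. Its \emph{cost} is
\[
\cC=\E|\cS|\,\log(8/z^2)+z\mu|O|.
\]

\begin{lemma}\label{le:block}
Attach to each $w$-block $Q$ at most $N$ fields $v$ of type (a), supported within distance $Cw$ of $Q$, with $\|v\|^2\le1/K$ and $|v|\le1/K$. Let $o_Q=\max_v|\int_\cF\dv v|$. If $\delta\le1$ and $\log N\le cK\delta^2$, then for any finite set $\mathfrak B$ of $w$-blocks
\[
\sum_{Q\in\mathfrak B}\Pb(o_Q>\delta)\le\frac{C\,\cC}{K\delta^2}+C|\mathfrak B|e^{-cK\delta^2}.
\]
The same holds for $\cI$ in place of $\cF$, with $\cC=0$.
\end{lemma}

\begin{proof}
We may assume $K\delta^2\ge1$. Choose $k$ blocks, and a field and a sign for each. The sum of these fields has squared norm at most $Ck/K$. Apply (\ref{gd}) to $t$ times this sum, where $t=c_1K\delta$ and $c_1$ is small. The term $C\|v\|^2$ is then at most $kt\delta/4$. Multiply by $e^{-kt\delta/2}$ and sum over all choices:
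\[
\E\,(z^2/8)^{|\cS|}\prod_{Q\in\mathfrak B}\bigl(1+e^{to_Q-t\delta/2}\bigr)\le e^{Cz\mu|O|}\bigl(1+2Ne^{-t\delta/4}\bigr)^{|\mathfrak B|}.
\]
Take logarithms and use Jensen's inequality. For $\cI$, use the second bound of Lemma \ref{le:gd} instead.
\end{proof}

Consider two windows of spatial side at least $w$ in a region of diameter $Cw$. Moving mass along one coordinate at a time, with the spatial moves spread over a $\tau$-interval of length $w$, writes the difference of their normalized indicators as $\dv v$ with $|v|\le Cw^{1-D}$. In particular,
\begin{equation}\label{two}
\sum_{Q\in\mathfrak B}\Pb\bigl(|\cF[Q]-\cF[Q^+]|>\delta\bigr)\le C\,\cC\,w^{2-D}\delta^{-2}+C|\mathfrak B|e^{-cw\delta^2}.
\end{equation}
By (\ref{lln}), $\cI[Q_w]\to m$ in probability as $w\to\infty$. Apply (\ref{two}) for $\cI$ to the $i$-th ancestor of $Q$, with $\delta=cm2^{-i/4}$, and sum over $i$. This gives
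\begin{equation}\label{dens}
\Pb\bigl(|\cI[Q]-m|>m/10\bigr)\le Ce^{-cw}.
\end{equation}

\subsection{Good points}

Let $\lambda$ be large. A quantity is \emph{negligible} if it is $O(\lambda^{-A})$ for every $A$, uniformly in the other scales. Choose a power of two $b\asymp(\log\lambda)^{1/2}$ and put $r=b^8$. In the rest of this section, windows are dyadic, with spatial side $b$ and height $r^{-D-3}$.

Call $x$ \emph{regular} if the ball of radius $2r$ about $x$ contains at most $r^{D+1}$ links, and every arc of diameter at least $b^4/4$ in this ball covers a $\tau$-interval of length $1/r$. If the second condition fails, some self-avoiding path of $\lfloor b^4/5\rfloor$ edges has a link on each edge within a common interval of length $1/r$. By (\ref{mecke}) this has probability at most $r^C(C/r)^{b^4/5}$. The first condition is a Poisson tail bound. So $x$ is regular up to negligible probability.

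An \emph{array} for an $r$-block $Q$ is a sequence of $b^4$ windows $W_i$ within distance $2r$ of $Q$, with $\operatorname{dist}(W_i,W_j)\ge|i-j|b^4/4$. Call $x$ \emph{good} if it is regular and every array for $Q_r(x)$ has at least two windows meeting $\cI\setminus\cF$. Good points have the following property.

\begin{quote}
(G) An arc from a good point $x$ to its first exit from the ball of radius $r$ about $x$ passes vertically through two empty windows that meet $\cI\setminus\cF$.
\end{quote}

Indeed, the arc crosses the shells $(i-\frac34)b^4\le|y-x|\le(i-\frac14)b^4$ for $1\le i\le b^4$. In each shell it covers more dyadic $\tau$-intervals than there are links in the ball, so it passes through an empty window. These windows form an array.

\begin{lemma}\label{le:good}
Let $w_1\ge r$, and let $V$ be a finite union of $w_1$-blocks. Let $\nu$ be a random measure on $V$ such that $\nu\le\lambda^{C}dx$ and
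\[
\nu(Q)\le\Theta\,w^{D-2}(w/w_1)^{1/3}\quad\text{for all $w$-blocks, }r\le w\le w_1 .
\]
Then, up to $|V|$ times a negligible term,
\[
\E\,\nu(\text{not good})\le Cr^D\Theta\,\cC+\E\,\nu\{x:\cF[Q_{w_1}(x)]>m/10\}.
\]
\end{lemma}

\begin{proof}
Let $\delta_w=cm\bigl((w/w_1)^{1/12}+(r/w)^{1/12}\bigr)$, with sum over the dyadic scales at most $m/10$. Apply (\ref{two}). For its first term use the second bound on $\nu$, and for its second term the first bound. The blocks with $|\cF[Q]-\cF[Q^+]|>\delta_w$, over all scales, then have mean mass at most $C\Theta\,\cC$ plus a negligible term.

For an array, spread the mass of $W_i$ through its dyadic ancestors and then to $Q$. This writes $1_{W_i}/|W_i|-1_Q/|Q|$ as $\dv v^i$, with $|v^i(y)|\le C(b+\operatorname{dist}(y,W_i))^{1-D}$. Since $D\ge3$, the scalar product of $v^i$ and $v^j$ is at most $C/(b+b^4|i-j|)$. So the average $v$ of the $v^i$ satisfies $\|v\|^2\le Cb^{-5}$ and $|v|\le Cb^{-5}$. There are at most $r^{Cb^4}=e^{o(b^5)}$ arrays. Hence Lemma \ref{le:block} applies to $\cF$ and to $\cI$, with $K=cb^5$ and $\delta=m/10$. The exceptional $r$-blocks have mean mass at most $Cr^D\Theta\,\cC$ plus a negligible term.

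Discard all these blocks, those in (\ref{dens}) with $w=r$, the $w_1$-blocks with $\cF[Q]>m/10$, and the irregular points. At each remaining point, the average of $(\cI\setminus\cF)[W_i]$ over any array is at least $m/2$. So the point is good.
\end{proof}

We also need the price of an exchange. Let $\mathcal B,\mathcal B'$ be events and let $y(\xi)$ be a point. Suppose that for every $\xi\in\mathcal B$ there is an exchange in an empty window within distance $2r$ of $y(\xi)$, all of whose results $\xi'$ satisfy $\xi'\in\mathcal B'$ and $|y(\xi')-y(\xi)|\le r$. The inserted links range over a set of measure at least $r^{-Cb}$. Given $\xi'$, they are determined by the window, for which there are at most $r^C$ choices. So (\ref{mecke}) gives
\begin{equation}\label{price}
\Pb(\mathcal B)\le r^{Cb}\,\Pb(\mathcal B')=\lambda^{o(1)}\,\Pb(\mathcal B').
\end{equation}

\subsection{Occupation times}

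\begin{proposition}\label{pr:occ}
For every $q\ge1$ and every $R$-block $Q$, $\ \E\sum_\gamma(\ell_\gamma(Q)/R^2)^q\le CR^{D-2}$.
\end{proposition}

\begin{proof}
Let $x$ be a uniform directed point of $Q$. Let $Z$ be the length in $Q$ of the forward path from $x$, stopped after one period if the loop is closed. Put $T(\lambda)=\Pb(Z\ge\lambda R^2)$. It suffices to bound $M=\sup_{\lambda\ge1}\lambda^qT(\lambda)$ uniformly in $R$, for every $q$. Note that $M<\infty$ because $Z\le R^D$.

Suppose that $M\to\infty$ along a sequence of $R$. Choose $\lambda$ with $T:=T(\lambda)\ge M\lambda^{-q}/2$. Then $\lambda\to\infty$, $R^{D-2}\ge\lambda$, negligible terms are $o(T)$, and
\[
T(\lambda')\le2(\lambda/\lambda')^q\,T\qquad(\lambda'\ge1).
\]
Put $\eta=\lambda^{-1/(10q)}$ and let $\cS$ consist of the loops with $\ell_\gamma(Q)\ge\eta\lambda R^2$. At least half of their directed points in $Q$ have $Z\ge\eta\lambda R^2/2$. With $O=\emptyset$ and $z=1$, the cost is therefore
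\[
\cC\le C\,T(\eta\lambda/2)R^{D-2}/(\eta\lambda)\le C\lambda^{-4/5}\,TR^{D-2}.
\]
By (\ref{lln}), $\cF[Q_w]\to0$ in probability as $w\to\infty$. Summing (\ref{two}) over the ancestors of $Q$ gives $\Pb(\cF[Q]>m/10)\le C\,\cC R^{2-D}+Ce^{-cR}=o(T)$. Lemma \ref{le:good}, with $\nu=dx$ on $Q$, $w_1=R$ and $\Theta=R^2$, now shows that $x$ fails to be good with probability $o(T)$.

For $\frac12\le s/(\lambda R^2)\le\frac34$, let $y_s\in Q$ be the point at which the length accumulated in $Q$ reaches $s$. The map $x\mapsto y_s$ on directed points is injective and preserves measure. So the event that $Z\ge\lambda R^2$ and $y_s$ is good has probability at least $T/2$.

On this event the path from $y_s$ leaves the ball of radius $r$ before it is stopped. By (G) it passes through an empty window which does not contain $x$ and which meets an infinite loop outside $\cS$. Exchange the two lines. The path from $x$ now continues along that loop, so the new value of $Z$ lies in $[s,s+2\eta\lambda R^2]$. Detours do not affect $Z$, since a window lies either inside or outside $Q$, and they move $y_s$ by at most $b$. By (\ref{price}),
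\[
T/2\le\lambda^{o(1)}\,\Pb(s\le Z\le s+2\eta\lambda R^2).
\]
The average of the right side over $s$ is at most $\lambda^{o(1)}\eta\,T(\lambda/2)=o(T)$. This is a contradiction.
\end{proof}

\subsection{Displacements and areas}

Interpolate the path linearly across the links, and put
\[
X_{st}=X_t-X_s,\qquad\XX_{st}=\int_s^tX_{su}\otimes dX_u,\qquad\rho(s,t)=\max\bigl(|X_{st}|,|\XX_{st}|^{1/2}\bigr).
\]
We call $\rho$ the \emph{size} of the arc. Reversing the arc transposes $\XX$. Together with Chen's relation $\XX_{su}=\XX_{st}+\XX_{tu}+X_{st}\otimes X_{tu}$, this shows that $\rho$ is symmetric and satisfies the triangle inequality. Let $Z_t=\sup\{\rho(0,u):u\le t\wedge|\gamma_x|\}$.

\begin{proposition}\label{pr:size}
For every $q\ge1$ and all $t\ge1$, $\ \|Z_t\|_q\le C\sqrt t$.
\end{proposition}

\begin{proof}
Let $q\ge30$. Let $M$ be the supremum of $\lambda^q\,\Pb(Z_l\ge2\lambda\sqrt l)$ over $\lambda\ge1$ and $1\le l\le l_{\max}$. It is finite by (\ref{jumps}), and it suffices to show that it stays bounded as $l_{\max}\to\infty$. If not, choose $l,\lambda$ attaining at least $M/2$, so that $\lambda\to\infty$. Put
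\[
L=\lambda\sqrt l,\qquad T=\Pb(Z_l\ge2L)\ge\lambda^{-q},\qquad\eta=\lambda^{-1/(10q)},
\]
and choose a power of two $w_1\asymp\sqrt{\lambda l}$. All constructions below are invariant in law under translations by $w_1\Z^D$. We take $x$ uniform in a $w_1$-block.

\emph{Step 1: the coarse path.} Replace each spatial position by the corner of its dyadic cube of side $b$. Let $\bar\rho,\bar Z$ refer to this coarse path, which does not see detours inside a window. Integration by parts gives $|\rho(0,t)-\bar\rho(0,t)|\le Cb(1+t+N_t)^{1/2}$. By (\ref{jumps}) and the choice of $l,\lambda$, we get $\Pb(\bar Z_l\ge L)\ge T-o(T)$ and
\begin{equation}\label{tail}
\Pb(\bar Z_t\ge\lambda'\sqrt t)\le C(\lambda/\lambda')^q\,T\qquad(1\le t\le l,\ \lambda^{1/2}\le\lambda'\le\lambda^2).
\end{equation}
Define
\[
(\epsilon,w_0)=(1,r)\ \text{ if }l\le\lambda^{13},\qquad(\epsilon,w_0)=(l\lambda^{-13},L\lambda^{-6})\ \text{ otherwise}.
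\]
In the second case $w_0=\lambda^{3/2}\sqrt\epsilon$. Let $\cP'$ be an independent Poisson set of intensity $\lambda/\epsilon$. Call a directed point a \emph{start} if $\bar Z_l\ge L$ and, on its path up to length $l\wedge|\gamma|$, all arcs of length at most $\epsilon$ have coarse size at most $w_0$ and all arcs of length $\epsilon$ meet $\cP'$. By (\ref{jumps}) or (\ref{tail}), the last two conditions fail with probability at most $C\lambda^{13-q/2}T$. So $\Pb(\text{start})\ge T/2$.

\emph{Step 2: the set $\cF$.} Call a point of $\cI$ \emph{fast} if it lies within length $4l$, along its loop, of an arc of length at most $l$ and coarse size at least $\eta L$. By (\ref{tail}) and the triangle inequality this has probability at most $C\lambda^{1/10}T$. Let $\cP$ have intensity $1/l$. Let $\cS$ consist of the arcs between consecutive points of $\cP$ that contain a fast point, and let $z=\lambda^{-q}$. Fast points form intervals of length at least $8l$. Hence, per unit volume,
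\[
\E|\cF|\le C\lambda^{1/10}T,\qquad\cC\le C\lambda^{1/10}\,T\,l^{-1}\log\lambda .
\]
We use Lemma \ref{le:good} per unit volume. To do so, take for $O=V$ a large cube, keep the segments contained in it, and let the cube grow with all other parameters fixed.

\emph{Step 3: the measure $\nu$.} For a start, let $t_s$ be the first $t$ with $\bar\rho(0,t)\ge s$. Let $\nu$ be the integral, over all starts, of the law of $X_{t_s+u}$, where $(s,u)$ is uniform in $[L/2,3L/4]\times[0,\epsilon]$. Its mean mass per unit volume is at least $T/2$.

One start puts mass at most $Cw_0/L$ on the levels $s$ for which $t_s$ lies in a given interval of length $\epsilon$. The starts that can reach a given point have measure at most $Cl$. Therefore
\begin{equation}\label{nu1}
\nu\le C\,\frac{l\,w_0}{L\,\epsilon}\,dx .
\end{equation}

Now let $Q$ be a $w$-block with $w_0\le w\le w_1$, and let $O$ be its $Cw$-neighbourhood. Let $N(Q)$ be the largest number of non-overlapping arcs in $O$ with ends in $\cP'$ and coarse size at least $w$. We claim that
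\begin{equation}\label{nu2}
\nu(Q)\le C\,l\,(w/L)\,N(Q).
\end{equation}
If $X_{t_s+u}\in Q$, follow the path from $t_s$ until its coarse size first reaches $3w$. This happens by $t_{s+5w}$, and the arc stays in $O$. Moving its ends inward to points of $\cP'$ leaves an arc of coarse size at least $w$. Divide the levels into intervals of length $10w$. If $j$ of them send mass to $Q$, then the start contributes at most $Cjw/L$ and supplies at least $j/2$ non-overlapping arcs. Finally, divide each loop into stretches of length comparable to $l$, counting a shorter loop as one stretch. The stretches fall into boundedly many classes, such that paths started in different stretches of one class do not overlap. Taking the largest $j$ in each stretch proves (\ref{nu2}).

Next we bound $N(Q)$. Along each coarse arc counted in $N(Q)$, one of the forms $w^{-1}dx^i$, $w^{-2}(x^i-x^i_Q)dx^j$ has an integral of modulus at least $c$; here $x_Q$ is the centre of $Q$. Cut the forms off outside a neighbourhood of $O$. Their integrals along coarse paths are line integrals of lattice fields of type (b), with $\|v\|^2\le Cbw^{D-2}$ and $|v|\le Cb/w$. Apply (\ref{gd}) to $C_1(\log\lambda)v$, with the Poisson set $\cP'$, $z=\lambda^{-16}$ and $C_1$ large. Since $z\mu|O|\le Cw^{D-2}$, Markov's inequality gives
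\[
\Pb(N(Q)\ge k)\le C\exp\bigl(-k+Cb\,w^{D-2}\log^2\lambda\bigr).
\]
So $N(Q)\le w^{D-2}\log^3\lambda$ up to negligible probability. There are $O(\log\lambda)$ scales $w$. By (\ref{nu1}), removing the exceptional blocks from $\nu$ loses negligible mass per unit volume.

What remains satisfies the hypotheses of Lemma \ref{le:good} with $\Theta=Cl\lambda^{-1/3}$. For $w\ge w_0$ this follows from (\ref{nu2}) and $w_1/L\asymp\lambda^{-1/2}$. For $r\le w<w_0$, (\ref{nu1}) gives $\nu(Q)\le Cl\,w^{D-2}\lambda^{-3}(w/w_0)^2$, and $w_1/w_0\asymp\lambda^{11/2}$. The points that are not good therefore have mean mass per unit volume at most
\[
Cr^D\Theta\,\cC+C\Theta w_1^{-2}\lambda^{1/10}T+o(T)=o(T).
\]

\emph{Step 4: the exchange.} On average over $(s,u)$, the event that $x$ is a start and $X_{t_s+u}$ is good thus has probability at least $T/4$. On this event, the coarse size gained inside the ball of radius $r$ about $X_{t_s+u}$ is at most $r^C$. So the path leaves the ball before $t_L$. By (G) it passes through an empty window that does not contain $x$ and contains a point $y\in\cI\setminus\cF$.

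The point $y$ is not fast. So the part of its loop within length $2l$ of $y$ avoids the path of $x$ up to $t_L$, and its arcs of length at most $l$ have coarse size below $\eta L$. Exchange the two lines. The coarse path of $x$ is unchanged up to the window, and then follows that of $y$. In particular $t_s$ is unchanged, and the new value of $\bar Z_l$ lies in $[s,s+2\eta L]$. By (\ref{price}) and (\ref{tail}), averaging over $(s,u)$ gives
\[
T/4\le\lambda^{o(1)}\,\eta\,\Pb(\bar Z_l\ge L/2)=o(T).
\]
This is a contradiction.
\end{proof}

\section{Large scale behaviour of the loops}\label{sec:large}

\subsection{Past and future}

Let $\hat\Pb$ be $\Pb$ conditioned on $0\in\cI$, with a uniform direction at $0$. It is invariant under the flow that moves the origin along its loop. Put
\[
X^R_t=R^{-1}X_{R^2t},\qquad\mathbf X^R_{st}=\bigl(X^R_t-X^R_s,\ R^{-2}\XX_{R^2s,R^2t}\bigr),\qquad f_R=f(\cdot/R).
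\]
Every sequence $R\to\infty$ has a subsequence with the following two properties, and we work along such a subsequence in this section.

First, by Proposition \ref{pr:size}, the finite dimensional distributions of $\mathbf X^R$ converge to those of a process $(B_t-B_s,\BB_{st})$. The limit is stationary and satisfies Chen's relation, $B$ is continuous with $B_0=0$, and $\|\BB_{st}\|_2\le C|t-s|$. Second, by the infrared bound,
\[
Uf(y)=\lim_R\frac1{2mR^2}\,\E\,\ell_{\gamma_0}\bigl(f(y+\cdot/R)\bigr)
\]
exists for $f\in C_c^\infty(\R^D)$, locally uniformly in $y$. Here $U$ is a convolution with $0\le\hat U(p)\le C|p|^{-2}$, so $Uf$ vanishes at infinity.

The variables $Y^R(f)=\int_0^\infty f(X^R_t)\,dt$ are bounded in every $L^q$, by Proposition \ref{pr:occ} and translation invariance. A \emph{past variable} is a fixed bounded Lipschitz function of finitely many $\mathbf X^R_{st}$ with $s<t\le0$. A \emph{future variable} is such a function of finitely many $\mathbf X^R_{st}$ with $0\le s<t$, or of $Y^R(f)$. For a future variable $Y$ and $y\in\Z^d\times\{0\}$, let $\bar Y_y$ be the average over both directions of $Y$, evaluated with the origin moved to $y$. Put $\bar Y_y=0$ if $y\notin\cI$.

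\begin{lemma}\label{le:ind}
For a past variable $A$, a future variable $Y$ and spatial cubes $\Lambda\ni0$,
\[
\lim_{|\Lambda|\to\infty}\limsup_R\Bigl|\hat\E\,A\Bigl(Y-\frac1{m|\Lambda|}\sum_{y\in\Lambda}\bar Y_y\Bigr)\Bigr|=0 .
\]
\end{lemma}

\begin{proof}
Let $\mathcal B_y$ be the event that $y\in\cI$ and $\gamma_y\ne\gamma_0$. By (\ref{lln}), the fraction of $y\in\Lambda$ in $\cI$ tends to $m$, and the fraction on $\gamma_0$ tends to $0$. So it suffices to prove that $\hat\E[1_{\mathcal B_y}A(Y-\bar Y_y)]\to0$ for fixed $y$.

Pass to a further subsequence along which $AY\to g$ weakly$^*$ in $L^\infty(\hat\Pb)$. Moving the origin by a fixed length changes $AY$ by $o(1)$ in probability, so $g$ is invariant under the flow. Choose bounded local functions $g_k$ with $\hat\E|g_k-g|\le2^{-k}$. By the ergodic theorem, almost surely
\[
g=\lim_k\lim_{t\to\infty}\frac1t\int_0^tg_k(\text{configuration seen from }X_{-u})\,du .
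\]
The right side does not change if the configuration and the backward path are modified in a bounded region.

Restrict to the event that a thin window containing $0$ and $y$ is empty; its probability is close to one. On $\mathcal B_y$, make an exchange of the lines of $0$ and $y$ just ahead of $0$, at uniformly random times. By taking a cross or a bar in the middle, we send the path from $0$ along a prescribed half of $\gamma_y$. By (\ref{mecke}), the new configuration $\xi'$ has a law with bounded density with respect to $\hat\Pb$, independent of $R$.

Up to bounded modifications and a bounded shift of the forward parameter, $\xi'$ has the old past of $0$ and the chosen future of $y$. So $(AY)(\xi')-A(\xi)Y_y(\xi)\to0$ in probability, where $Y_y$ refers to the chosen half. Also $g(\xi')=g(\xi)$ almost surely. On the event considered, the means of $AY_y$ and of $AY$ therefore both tend to the mean of $g$.
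\end{proof}

\subsection{The Brownian limit}

\begin{proposition}\label{pr:bm}
The process $B$ is a Brownian motion with $\E e^{ip\cdot B_t}=e^{-t\psi(p)}$ for $t\geq 0$, where
\[
\psi(p)=1/\hat U(p)=\psi_0p_0^2+\psi_1|k|^2,\qquad p=(p_0,k),\quad\psi_0,\psi_1>0 .
\]
Moreover $\BB$ is its iterated Stratonovich integral.
\end{proposition}

\begin{proof}
Let $0\le f\in C_c^\infty$ and $F(x)=1_\cI(x)R^{-2}\ell_{\gamma_x}(f_R)$. Take $x$ uniform in $R$ times a fixed bounded set. Omitting $1_\cI$ changes $F$ by $o(1)$ in $L^1$, by Proposition \ref{pr:occ}. So the average of $F$ over a block $Q\ni x$ of side comparable to $\delta R$ is close to $R^{-2}|Q|^{-1}\sum_\gamma\ell_\gamma(Q)\ell_\gamma(f_R)$. By Lemma \ref{le:ly}, polarization and Proposition \ref{pr:occ}, this sum has variance $O_\delta(R^{2-D})$. Its mean is close to $2mUf(x/R)$ if $\delta$ is small.

Next we descend to a fixed scale $b$. For $a>0$ the set $\{F>a\}$ is a union of whole loops, with cost at most $CR^{D-2}/a$. Apply (\ref{two}) at the scales $b\le w\le\delta R$, with thresholds $w^{-1/4}+(w/R)^{1/2}$. The probability of failure at scale $w$ is at most $Cw/(aR)+Ce^{-c\sqrt w}$. Lemma \ref{le:block} compares in the same way a $b$-block with any of its horizontal slices, viewed as a limit of thin windows. Integrate over $a$, using the moment bounds on $F$. We find that the average of $F$ over the dyadic spatial $b$-cube containing $x$ tends to $2mUf(x/R)$ in $L^1$, when first $R\to\infty$ and then $b\to\infty$.

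After a truncation of $Y^R$, Lemma \ref{le:ind} now gives
\[
\hat\E\bigl[A_y\,Y^R(f(y+\cdot))\bigr]-\hat\E[A_y]\,Uf(y)\to0\quad\text{in }L^1_{\rm loc}(dy)
\]
for any bounded measurable family of past variables $A_y$. Let $\Psi$ be a bounded Lipschitz function of finitely many $X^R_{t_i}$ with $0\le t_i\le t$, and let $g\in C_c^\infty$. Move the origin to $X^R_t$, take $A_y=\Psi\,g(y-X^R_t)$ and integrate over $y$. The moment bounds control large $|X^R_t|$. Letting $g$ tend to a delta function, we obtain
\begin{equation}\label{pot}
\lim_R\hat\E\Bigl[\Psi\int_t^\infty f(X^R_u)\,du\Bigr]=\E\bigl[\Psi\,Uf(B_t)\bigr].
\end{equation}
Hence $Uf(B_t)+\int_0^tf(B_u)\,du$ is a martingale for all $f\in C_c^\infty$. By Fourier transformation, so is $\hat U(p)e^{ip\cdot B_t}+\int_0^te^{ip\cdot B_u}du$ for almost every $p$. This forces $\hat U(p)\ne0$, and $e^{ip\cdot B_t+t/\hat U(p)}$ is a martingale. So $B$ has stationary independent increments, and being continuous it is a Brownian motion. The symmetries of $\Pb$ give the form of $\psi$, and the infrared bound gives $\psi_0,\psi_1>0$.

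Let $\mathcal A_{st}$ be the difference between $\BB_{st}$ and the iterated Stratonovich integral. It is antisymmetric, additive in the interval, and $\|\mathcal A_{st}\|_2\le C|t-s|$. So $t\mapsto\mathcal A_{0t}$ is differentiable in $L^2$ almost everywhere, and by stationarity everywhere. Its derivative $\mathcal A'$ at $0$ is measurable with respect to the past.

Let $Y^{\rm rev}$ denote $Y$ evaluated on the reversed path. In the limit, Lemma \ref{le:ind} implies
\[
|\E\,AY|\le C\|A\|_\infty\,\E|Y+Y^{\rm rev}| .
\]
By approximation this holds for all bounded $A$ measurable in the past and all integrable $Y$ measurable in the future. Take an entry of $\mathcal A_{0t}/t$ for $Y$, and the sign of the same entry of $\mathcal A'$ for $A$. Then $Y^{\rm rev}$ is that entry of $-\mathcal A_{-t,0}/t$. As $t\downarrow0$ the right side tends to zero. Thus $\mathcal A'=0$, and $\mathcal A=0$.
\end{proof}

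\subsection{Sums over loops}

For a smooth compactly supported $1$-form $a$ on $\R^D$, let $I_\gamma=\int_\gamma a(X/R)\cdot dX$. We extend $\psi$ to a Hermitian form on $\mathbb C^D$.

\begin{proposition}\label{pr:sum}
For real $f\in C_c^\infty(\R^D)$ and real $a$,
\begin{align}
R^{-D-2}\sum_\gamma\ell_\gamma(f_R)^2&\to2m\int\frac{|\hat f(p)|^2}{\psi(p)}\frac{dp}{(2\pi)^D}\quad\text{in }L^2,\label{sum1}\\
R^{-D}\,\E\sum_\gamma I_\gamma^2&\to2m\int\min_{u\in\mathbb C}\psi\bigl(\hat a(p)-up\bigr)\frac{dp}{(2\pi)^D}.\label{sum2}
\end{align}
\end{proposition}

\begin{proof}
In (\ref{sum1}) the mean converges by Proposition \ref{pr:bm}. The variance tends to zero by Lemma \ref{le:ly}, polarization and Proposition \ref{pr:occ}.

For (\ref{sum2}), stop the path after one period and let $I_{st}$ be the line integral between $s$ and $t$. Put
\[
\mathcal R_{st}=I_{st}-a(X_s/R)\cdot X_{st}-R^{-1}\nabla a(X_s/R):\XX_{st}.
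\]
By Taylor's formula and Chen's relation, $|\mathcal R_{su}-\mathcal R_{st}-\mathcal R_{tu}|\le CR^{-2}(\rho(s,t)+\rho(t,u))^3$. For $t-s\le2$, (\ref{jumps}) gives $\|\mathcal R_{st}\|_q\le CR^{-2}$. Repeated bisection and Proposition \ref{pr:size} yield
\[
\|\mathcal R_{0t}\|_q\le Ct^{3/2}R^{-2}\qquad(t\ge1).
\]
Divide a macroscopic interval into steps of length $\delta R^2$. The total error in $I/R$ is $O(\sqrt\delta)$. By Proposition \ref{pr:bm}, the variables $R^{-1}I_{R^2s,R^2t}$ on infinite loops therefore converge jointly to the Stratonovich integrals of $a$. On all loops they are bounded in every $L^q$. Moreover, the path from $x$ reaches the support of $a(\cdot/R)$ within length $2R^2$ with probability $O((1+|x|/R)^{-q})$, for every $q$.

Consider first the closed loops with $t/2<|\gamma|\le t$, where $2\le t\le2R^2$ is dyadic. Since $X_{0t}=0$ on them, the restriction of $I_{\gamma_x}$ to this event has $L^4$ norm at most $Ct/R$. Write $\sum I_\gamma^2=\int I_{\gamma_x}^2|\gamma_x|^{-1}dx$. These loops contribute to (\ref{sum2}) at most
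\[
C\sum_t(t/R^2)\,\Pb(t/2<|\gamma_0|<\infty)^{1/4}\to0 .
\]
A loop with $|\gamma|\le1$ and $N$ jumps contains a link and has $|I_\gamma|\le CN^2/R$. By (\ref{mecke}), used as for (\ref{jumps}), such loops contribute $O(R^{-2})$.

If $|\gamma|>R^2$, then $I_\gamma/R=R^{-2}\int_\gamma\iota\,dx$, where $\iota(x)=R^{-1}I_{0,R^2}$ is computed from $x$ along an orientation of $\gamma$. For any random function $\iota$, the Cauchy--Schwarz inequality and Proposition \ref{pr:occ} give
\[
\Bigl(R^{2-D}\,\E\sum_\gamma\Bigl(R^{-2}\!\int_\gamma\iota\Bigr)^2\Bigr)^{1/2}\le C\sum_Q\Bigl(R^{-D}\!\int_Q\E\,\iota^4\Bigr)^{1/4},
\]
where $Q$ runs over the blocks of one side comparable to $R$. As $\Pb(R^2<|\gamma_0|<\infty)\to0$, the remaining closed loops can be dropped. With a uniformly small error we can also truncate $\iota$ continuously, so that it is bounded and compactly supported in $x/R$. The left side of (\ref{sum2}) then becomes
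\[
mR^{-D}\int dx\int_{-\infty}^\infty dt\ \hat\E\bigl[\iota(x)\,\iota(x+X_{R^2t})\bigr].
\]
Large $|t|$ contribute little, by (\ref{pot}). So this converges to the corresponding expression for Brownian motion.

In that expression the truncation can be removed. Indeed, the part $|t|\le1$ is bounded by $2m\int\E\,\iota(y)^2dy$. By the Markov property the rest is $2m\int h_-Uh_+$, with $h_+(y)=\E\,\iota(y)$ and $h_-(y)=\E\,\iota(y-B_1)$, and this form is continuous on $L^1\cap L^2$. By Plancherel's theorem the limit is
\[
m\int\frac{dp}{(2\pi)^D}\ \lim_{t\to\infty}\frac1t\,\E\Bigl|\int_0^te^{ip\cdot B}\,\hat a(p)\circ dB\Bigr|^2 .
\]
Write $\hat a(p)=up+v$ with $v$ orthogonal to $p$ for the form $\psi$. The integral of the first part is bounded. That of the second is an It\^o integral, with variance $2t\psi(v)$. This proves (\ref{sum2}).
\end{proof}

\section{The Goldstone boson}

\subsection{The Goldstone mode at long wavelengths}

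The charge density and the phase are
\[
n_x=\tfrac12\sigma^3_x,\qquad\varphi_x=-\sigma^2_x/m,\qquad\text{so that}\quad[n_x,\varphi_x]=i\sigma^1_x/m .
\]
For $A=n,\varphi$ the dynamical structure factor is defined by
\[
\omega(\alpha_t(A_x)A_0)=\int e^{ik\cdot x-iEt}\,S_A(k,dE)\frac{dk}{(2\pi)^d}.
\]
To fix it for every $k$, put $C_A(x,t)=\frac i2\partial_t\,\omega([\alpha_t(A_x),A_0])$. This function is positive definite, and the Lieb--Robinson bound \cite{LR} gives
\begin{equation}\label{lr}
|C_A(x,t)|\le Ce^{-|x|+C|t|}.
\end{equation}
The identity $\sum_xe^{-ik\cdot x}C_A(x,t)=\int\cos(Et)\,E\,S_A(k,dE)$ then selects a version of $S_A$ on $E>0$ for which $E\,S_A(k,dE)$ is vaguely continuous in $k$. For $0<|k|\le1$,
\begin{equation}\label{rules}
\int E\,S_n\le C|k|^2,\qquad\int\frac{S_n}E\le C,\qquad\int E\,S_\varphi\le C,\qquad\int\frac{S_\varphi}E\le\frac C{|k|^2}.
\end{equation}
The first moments are double commutators. The other two bounds are Gaussian domination to second order, and hold for every such $k$ by lower semicontinuity. Gaussian domination and (\ref{lln}) also exclude spectral weight at $E=0$ for $|k|\le1$.

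We also need the response to a gauge field $a=(a_0,\vec a)$ in imaginary time. Add $-i\sum_xa_0(x,\tau)n_x$ to the Hamiltonian, and replace $\Phi_{xy}$ by $e^{-ia_{xy}n_x}\Phi_{xy}e^{ia_{xy}n_x}$ with $a_{xy}=\int_x^y\vec a$. Let $\mathcal Z_j(a)$ be the trace of the time ordered exponential. By (\ref{rule}), each piece receives the factor $\cos(\frac12\int a)$. Hence
\[
\mathcal K(a):=-\lim_j\frac{d^2}{ds^2}\log\mathcal Z_j(sa)\Big|_{s=0}=\frac14\,\E\sum_\gamma\Bigl(\int_\gamma a\Bigr)^2 .
\]

\begin{theorem}\label{th:spec}
Let $d\ge2$ and $0<\Delta<1$, and let Assumption \ref{as} hold. There are $\kappa,c_s\in(0,\infty)$ such that, for every bounded continuous $F$ on $[0,\infty)$,
\begin{align*}
\lim_{k\to0}\frac1{|k|}\int F(E/|k|)\,S_n(k,dE)&=\frac{\kappa c_s}2\,F(c_s),\\
\lim_{k\to0}|k|\int F(E/|k|)\,S_\varphi(k,dE)&=\frac1{2\kappa c_s}\,F(c_s).
\end{align*}
Moreover, for every real smooth $a$ of compact support,
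\[
\lim_{R\to\infty}R^{-D}\mathcal K\bigl(a(\cdot/R)\bigr)=\inf_{\chi\in C_c^\infty}\int_{\R^D}\kappa\,(a_0-\partial_\tau\chi)^2+\kappa c_s^2\,|\vec a-\nabla\chi|^2 .
\]
\end{theorem}

\begin{proof}
Work first along a subsequence as in Section \ref{sec:large}, and put $\kappa=m\psi_0/2$ and $c_s^2=\psi_1/\psi_0$. The last formula is then (\ref{sum2}).

Define $S^R_n(k,dE)=R\,S_n(k/R,dE/R)$ and $S^R_\varphi(k,dE)=R^{-1}S_\varphi(k/R,dE/R)$. By (\ref{rules}), the measures $S_A^R(k,dE)\,dk$ are relatively compact over bounded sets of $k$, and no mass escapes to $k=0$, $E=0$ or $E=\infty$. Use (\ref{sum1}), and (\ref{sum2}) with $\vec a=0$. They show that any limit point satisfies
\[
\int\frac{2E\,S^\infty_\varphi(k,dE)}{E^2+p_0^2}=\frac1{\kappa(p_0^2+c_s^2|k|^2)},\qquad
\int\frac{2E\,S^\infty_n(k,dE)}{E^2+p_0^2}=\frac{\kappa c_s^2|k|^2}{p_0^2+c_s^2|k|^2}.
\]
By uniqueness for the Stieltjes transform, both measures are point masses at $E=c_s|k|$, with weights $1/(2\kappa c_s|k|)$ and $\kappa c_s|k|/2$.

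This convergence is weak in $k$. To make it pointwise, take an even $g\in C_c^\infty(\R)$ and put $s^R(k)=\int\hat g(E)E\,S^R_A(k,dE)$. By (\ref{lr}), up to an exponentially small error, $s^R$ is a trigonometric sum with frequencies $x/R$ in a fixed ball. It is therefore reproduced by convolution with a fixed Schwartz function. Since $|s^R(k)|\le C(1+|k|^2)$, it converges locally uniformly. Taking $|k|=1$ and using the tightness given by (\ref{rules}), we obtain the first two formulas along the subsequence, uniformly in the direction.

It remains to show that $\kappa$ and $c_s$ do not depend on the subsequence. For small $u\in\R^d$, the function $s\mapsto\sum_xC_\varphi(x,s+u\cdot x)$ is continuous by (\ref{lr}), and it is positive definite. If $\int g=1$, then
\[
\int g(s)\sum_xC_\varphi(x,Rs+u\cdot x)\,ds
\]
converges, along all $R\to\infty$, to the atom at zero of its spectral measure. This expression is the pairing of $\sum_xC_\varphi(x,Rt)\,\delta_{x/R}$ with $g(t-u\cdot x)$. By (\ref{lr}) only a compact set contributes in the limit.

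Along our subsequence these distributions converge to the one with spatial Fourier transform $\cos(c_s|k|t)/(2\kappa)$. It equals $\partial_t(G_+-G_-)/(2\kappa)$, where $G_\pm$ are the retarded and advanced fundamental solutions of $\partial_t^2-c_s^2\nabla^2$. Their images under $s=t-u\cdot x$ are the corresponding fundamental solutions of $(1-c_s^2|u|^2)\partial_s^2$. So the atom equals
\[
\frac1{2\kappa(1-c_s^2|u|^2)}
\]
for all small $u$. This determines $\kappa$ and $c_s$.
\end{proof}

The last formula of the theorem identifies $\kappa$ as the compressibility and $\rho_s=\kappa c_s^2$ as the superfluid stiffness. With $F=1$, the first formula is Feynman's relation for the static structure factor. The residue of the phase propagator $1/(\kappa p_0^2+\rho_s|k|^2)$ is Josephson's relation.

\subsection{Canonical coordinates}

For real $f,g\in C_c^\infty(\R^d)$ define the fluctuation operators
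\[
Q_R(g)=R^{-(d-1)/2}\sum_xg(x/R)\,n_x,\qquad P_R(f)=R^{-(d+1)/2}\sum_xf(x/R)\,\varphi_x,
\]
and put $W_R(g,f)=e^{i(Q_R(g)+P_R(f))}$. Let $Q,P$ be the free field with
\[
[Q(g),P(f)]=i\int gf,\qquad\tilde H=\frac12\int:\kappa^{-1}Q^2+\kappa c_s^2|\nabla P|^2: .
\]
Denote its Fock vacuum by $\tilde\Omega$, its dynamics by $\tilde\alpha_t$ and its Weyl operators by $W(g,f)$.

\begin{theorem}\label{th:field}
Under the hypotheses of Theorem \ref{th:spec}, for all real times $t_1,\dots,t_N$ and all test functions,
\[
\lim_{R\to\infty}\omega\Bigl(\prod_{i=1}^N\alpha_{Rt_i}\bigl(W_R(g_i,f_i)\bigr)\Bigr)=\Bigl(\tilde\Omega,\prod_{i=1}^N\tilde\alpha_{t_i}\bigl(W(g_i,f_i)\bigr)\tilde\Omega\Bigr).
\]
\end{theorem}

\begin{proof}
We begin with equal times. Put $M_R(u)=m^{-1}R^{-d}\sum_xu(x/R)\sigma^1_x$. The Baker--Campbell--Hausdorff formula, applied at each site, gives in norm
\[
W_R(g,f)W_R(g',f')=W_R(g+g',f+f')\,e^{-\frac i2M_R(gf'-fg')}+O(R^{-(d-1)/2}).
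\]
The commutators of $M_R$ with the $W_R$ tend to zero in norm, and $(M_R(u)-\int u)\Omega\to0$ by (\ref{lln}). So every limit point of $\omega(W_R(g,f))$ defines a state on the Weyl algebra.

Since $H_{\Lambda,h}$ and $\sigma^2$ are real and $\sigma^3$ is imaginary, $\omega(Q_RP_R+P_RQ_R)=0$. By Theorem \ref{th:spec} and (\ref{rules}),
\[
\omega\bigl((Q_R(g)+P_R(f))^2\bigr)\to\int\Bigl(\frac{\kappa c_s|k|}2|\hat g|^2+\frac{|\hat f|^2}{2\kappa c_s|k|}\Bigr)\frac{dk}{(2\pi)^d},
\]
which is the variance in the vacuum. A limit state therefore extends continuously to the one-particle space, and its second moments are at most those of the vacuum. For each annihilation operator $\mathsf a$, the commutation relations then show that $\mathsf a^*\mathsf a$ has expectation at most zero. So the state is the vacuum.

Next we show that, for $s\ge0$,
\begin{equation}\label{eucl}
\bigl(e^{iP_R(f)}\Omega,\,e^{-sRH}e^{iP_R(f')}\Omega\bigr)\to\bigl(e^{iP(f)}\tilde\Omega,\,e^{-s\tilde H}e^{iP(f')}\tilde\Omega\bigr).
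\end{equation}
By Lemma \ref{le:loop} the left side is $\E\exp(i\sum_\gamma\pm\phi_\gamma)$, with independent fair signs. Here $\phi_\gamma$ is the integral over $\gamma$ of a signed measure carried by two time slices. Smooth this measure in time on the scale $\delta R$. By Theorem \ref{th:spec}, the resulting change of $\sum\pm\phi_\gamma$ tends to zero in $L^2$ when $R\to\infty$ and then $\delta\to0$. After smoothing, $\sum\phi_\gamma^2$ converges in probability to the free covariance by (\ref{sum1}), and $\E\sum\phi_\gamma^4=O(R^{2-D})$ by Proposition \ref{pr:occ}. So $\E\prod\cos\phi_\gamma$ has the Gaussian limit, and (\ref{eucl}) follows.

Finally we pass to real times. The vectors $e^{iP(f)}\tilde\Omega$ are total in Fock space. Say that $\Psi_R\to\Psi$ if $\|\Psi_R\|\to\|\Psi\|$ and $(e^{iP_R(f)}\Omega,\Psi_R)\to(e^{iP(f)}\tilde\Omega,\Psi)$ for all $f$. A finite linear combination of the generating vectors that approximates $\Psi$ then also approximates $\Psi_R$. Hence uniformly bounded operators preserve this convergence as soon as they do so on the generating vectors.

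By the first two steps, this applies to $W_R(g,f)$ and to $e^{-sRH}$. By the Stone--Weierstrass theorem it applies to $F(RH)$ for every $F$ continuous on $[0,\infty]$. In particular, the spectral measures of $RH$ in a convergent family of vectors are tight, so it applies to $e^{itRH}$ as well. Acting on $\Omega$ with these operators one after another proves the theorem.
\end{proof}

In the limit, $\partial_t(\kappa P)=-Q$ and $\partial_tQ=-c_s^2\nabla^2(\kappa P)$. Thus $(Q,\kappa P)$ is the canonical pair proposed in \cite{MV}, obtained here with wave packets in place of plane waves. The frequency $\epsilon_k$ of that paper is $c_s|k|$, its quantization parameter $c_0$ is the compressibility, and its canonical order parameter is $\kappa$ times the phase.

\end{document}
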